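\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}[prop]{Definition}
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\comp}{comp}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\wind}{wind}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\WFh{\WF_h}
\def\HS{\mathrm{HS}}
\def\OO{\mathcal O}
\def\rr{\mathbf r}
\def\dd{\mathbf d}
\def\HH{\mathbf H}
\def\YY{\mathcal Y}
\def\LL{\mathscr L}

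\title[Resonance bands and sharp Weyl asymptotics]
{Resonance bands and sharp Weyl asymptotics\\ for normally hyperbolic trapped sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count scattering resonances generated by a symplectic normally hyperbolic trapped set of class $C^1$ and of any codimension. Each gap in the spectrum of an explicit linear cocycle over the trapped set gives a resonance free strip, and the resonances between any two such strips obey a Weyl law. If the trapped set is $C^3$, the relative remainder is $\OO(h)$, which is optimal. Neither $r$-normal hyperbolicity nor regularity of the incoming and outgoing tails is assumed. The main step is to write the number of resonances as a winding number, which can be computed from a projector known only approximately.
\end{abstract}

\maketitle

\addtocounter{section}{1}
\addcontentsline{toc}{section}{1. Introduction}

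If $P$ is an elliptic self-adjoint semiclassical operator on a compact $n$-dimensional manifold, and the endpoints of an interval $I$ are regular values of its symbol $p$, then the number of eigenvalues of $P$ in $I$ is
\begin{equation}\label{e:compact}
(2\pi h)^{-n}\big(\Vol_\sigma(p^{-1}(I))+\OO(h)\big),
\end{equation}
where $\Vol_\sigma$ is the symplectic volume. In scattering problems one counts resonances in place of eigenvalues, and the trapped set $K$ takes over the role of the phase space. Dyatlov~\cite{Dy15} obtained the leading term of~\eqref{e:compact} for the first band of resonances when $K$ has codimension two, is $r$-normally hyperbolic with $r$ large, and has pinched normal expansion rates. In~\cite[\S2.2]{Dy15} he asked about deeper bands, higher codimension, and the $\OO(h)$ remainder.

This paper answers these three questions about counting, and removes the assumption of $r$-normal hyperbolicity; see Theorems~\ref{t:gaps} and~\ref{t:weyl}.

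\smallsection{Setup}
We use the framework of~\cite{Dy15}, recalled in~\S\ref{s:assumptions}. Resonances are the poles of $\mathcal R(\omega)=\mathcal P(\omega)^{-1}:\mathcal H_2\to\mathcal H_1$, where $\mathcal P(\omega)$ is a Fredholm family in the region $\Re\omega\in[\alpha_0,\alpha_1]$, $|\Im\omega|\leq C_0h$. The basic example is the complex scaled version of $h^2\Delta+V-\omega^2$ with $V\in C_0^\infty(\mathbb R^n;\mathbb R)$. There $C_0$ is arbitrary and the classical flow is $\varphi^t=e^{tH_p}$ with $p=\sqrt{|\xi|^2+V}$.

We assume that, at energies near $[\alpha_0,\alpha_1]$, the trapped set $K$ is a symplectic $C^1$ manifold of dimension $2m=2(n-d)$. We also assume that the symplectic complement of $TK$ is the sum of an unstable bundle $\mathcal V_+$ and a stable bundle $\mathcal V_-$, with expansion rates between $\nu_{\min}>0$ and $\nu_{\max}$; see~\S\ref{s:dynamics}. No condition is imposed on the flow along $K$.

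For $\kappa\in K$, the linearized flow takes functions on $\mathcal V_+(\kappa)$ to functions on $\mathcal V_+(\varphi^t\kappa)$:
\begin{equation}\label{e:M}
M_t\phi=\big|\det d\varphi^t|_{\mathcal V_+(\kappa)}\big|^{-1/2}\,\phi\circ d\varphi^{-t}.
\end{equation}
Let $\mathcal F_k$ be the bundle of homogeneous polynomials of degree $k$ on $\mathcal V_+$.
\begin{defi}\label{d:gap}
A number $\gamma\geq0$ is a \emph{gap value} if for each $k\geq0$ there are $C,c>0$ and a continuous $M_t$-invariant splitting $\mathcal F_k=\mathcal F_k'\oplus\mathcal F_k''$ with
$$
\|M_{-t}|_{\mathcal F_k'}\|\leq Ce^{(\gamma-c)t},\qquad
\|M_t|_{\mathcal F_k''}\|\leq Ce^{-(\gamma+c)t},\qquad t\geq0.
$$
We put $\mathbf n_\gamma=\sum_k\dim\mathcal F_k'$, which is a locally constant function on $K$.
\end{defi}
The decay rates of $M_t$ on $\mathcal F_k$ lie in the interval
$$
\mathcal B_k:=\big[(k+d/2)\nu_{\min},\,(k+d/2)\nu_{\max}\big].
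$$
Hence $\mathbf n_\gamma$ is finite, and every $\gamma\geq 0$ outside $\bigcup_k\mathcal B_k$ is a gap value. For $d>1$ there may be further gap values inside the intervals $\mathcal B_k$.

\smallsection{Distribution of resonances}
Gap values give resonance free strips:
\begin{theo}\label{t:gaps}
Under the assumptions of~\S\S\ref{s:assumptions} and~\ref{s:dynamics}, let $\mathcal G\subset[0,C_0)$ be a compact set of gap values and let $\varepsilon>0$. For small $h$, no $\omega$ with $\Re\omega\in[\alpha_0,\alpha_1]$ and $\Im\omega=-\gamma h$, $\gamma\in\mathcal G$, is a resonance, and for these $\omega$
\begin{equation}\label{e:gaps}
\|\mathcal R(\omega)\|_{\mathcal H_2\to\mathcal H_1}\leq Ch^{-1-\gamma/\nu_{\min}-\varepsilon}.
\end{equation}
\end{theo}
Our main result counts the resonances above any such strip, with multiplicity.
\begin{theo}\label{t:weyl}
Under the assumptions of~\S\S\ref{s:assumptions} and~\ref{s:dynamics}, let $\gamma\in(0,C_0)$ be a gap value and let $I=[E_0,E_1]\subset(\alpha_0,\alpha_1)$. Then
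\begin{equation}\label{e:weyl}
\begin{gathered}
\#\big(\Res\cap\{\Re\omega\in I,\ -\gamma h\leq\Im\omega\leq0\}\big)\\
=(2\pi h)^{-m}\Big(\int_{K\cap p^{-1}(I)}\mathbf n_\gamma\,d\Vol_\sigma+\mathfrak r(h)\Big),
\end{gathered}
\end{equation}
where $d\Vol_\sigma$ is the symplectic volume on $K$ and:
\begin{enumerate}
\item[(A)] $\mathfrak r(h)=o(1)$ if $K\cap p^{-1}(\partial I)$ has measure zero in $K$;
\item[(B)] $\mathfrak r(h)=\OO(h)$ if $K$ is $C^3$ and $dp\neq0$ on $K\cap p^{-1}(\partial I)$.
\end{enumerate}
\end{theo}
Subtracting~\eqref{e:weyl} for two gap values gives the Weyl law between them. For instance, if $\mathcal B_k\subset(0,C_0)$ is disjoint from the other intervals, the $k$-th band contains
$$
\binom{k+d-1}{d-1}(2\pi h)^{-m}\big(\Vol_\sigma(K\cap p^{-1}(I))+\OO(h)\big)
$$
resonances in case~(B). The remainder is optimal; see Appendix~\ref{s:example}.

The case $d=1$, $k=0$ contains~\cite[Theorem~2]{Dy15}. Even there, the pinching condition $\nu_{\max}<2\nu_{\min}$ is relaxed to $\nu_{\max}<3\nu_{\min}$, and $o(1)$ becomes $\OO(h)$ for regular endpoints. For $\gamma<\nu_{\min}$, the bound~\eqref{e:gaps} improves the bound $Ch^{-2}$ of~\cite[Theorem~1]{Dy15}.

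\smallsection{Approximate projectors}
The proof in~\cite{Dy15} uses a Fourier integral operator which is idempotent and commutes with the Hamiltonian modulo $\OO(h^\infty)$. That construction needs regular tails. We use instead an operator $\Pi$ concentrated within distance $\OO(h^{1/2})$ of $K$, which satisfies, at the relevant energies,
$$
\Pi^2=\Pi+o(1),\qquad [P,\Pi]=\OO(h).
$$
It approximates the projector onto $\bigoplus\mathcal F_k'$ only up to a small error which does not tend to zero with $h$. This is enough for the sharp remainder, because a winding number feels a homotopy only at the endpoints of $I$.

\smallsection{Related work}
The first resonance free strip for normally hyperbolic trapping is due to G\'erard--Sj\"ostrand~\cite{GS88} in the analytic case, and to Wunsch--Zworski~\cite{WZ} and Nonnenmacher--Zworski~\cite{NZ} in the smooth case. The paper~\cite{NZ} allows any $d$ and continuous $\mathcal V_\pm$. On the real axis it gives the bound $h^{-1}\log(1/h)$, which is better than~\eqref{e:gaps}. Dyatlov~\cite{Dy16} found the deeper strips for $d=1$ under $r$-normal hyperbolicity, without counting the resonances between them. Lower resolvent bounds in terms of Lyapunov exponents are proved in~\cite{DW}, and upper bounds on the number of resonances in~\cite{SZ}. For a single hyperbolic closed orbit, the individual resonances are described in~\cite{GS87}. See~\cite{DyBH} for black holes, and~\cite{Ta} for recent work on coherent states under $r$-normal hyperbolicity.

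The closest results without regularity of $\mathcal V_\pm$ are those of Faure--Tsujii~\cite{FT15,FT} on transfer operators of prequantum Anosov maps and contact Anosov flows. They prove a band structure and leading order Weyl asymptotics for isolated bands; their trapped set is smooth. We take from their work the bundles $\mathcal F_k$, the Taylor projectors, and the use of wave packets to separate the directions tangent and normal to $K$. To our knowledge, the $\OO(h)$ remainder was not previously known even under the assumptions of~\cite{Dy15}.

Several other tools are borrowed. The cone estimate of~\S\ref{s:reduction} is in the spirit of~\cite{BT}. The class $\LL$ is a rough version of the Hermite operators of~\cite{BG}. The functional in~\S\ref{s:measure} is a two-microlocal defect measure as in~\cite{Ni,FK}, and the correction $V$ in~\S\ref{s:projectors} is Kato's adiabatic term~\cite{Ka}. Sharp counting by perturbation determinants goes back to Markus--Matsaev~\cite{MM} and Sj\"ostrand~\cite{Sj}; adapting the latter paper was suggested in~\cite[\S2.2]{Dy15}. The expressions $3A^2-2A^3$ and $e^{2\pi iA}$ for an almost idempotent $A$ are familiar from index theory.

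\section{Outline of the paper}

\subsection{Ideas of the proofs}\quad

\smallsection{Proof of Theorem~\ref{t:gaps}}
We iterate the propagator over a fixed time to control an approximate resonant state by its size within distance $\OO(h^{1/2})$ of $K$. The same iteration shows decay in the stable cone at that scale. The rescaled state therefore has a nonzero defect measure, which can be tested against the Taylor coefficients in the unstable variable. This measure is an eigenvector of $M_t$, and Definition~\ref{d:gap} rules that out. The argument also applies after adding $ih\beta\Pi$ to the operator, which moves the resonances above the gap vertically by $h\beta$.

\smallsection{Proof of Theorem~\ref{t:weyl}}
For $\beta=-L$ with $L$ large, the perturbed operator has no resonances above the gap. We take the determinant of $\mathcal P(\omega)$ relative to this operator. The number of resonances is, up to a small error, its winding number along the line $\Im\omega=-\gamma h$. We then deform $\mathcal P(\omega)$ by increasing $\beta$ to $L$. No resonance crosses the line, and at the end the determinant is explicit. Each deformation costs the square of a Hilbert--Schmidt norm at $\partial I$, which is $\OO(h^{1-m})$ in case~(B). What remains is a trace, whose term of relative size $h^{1/2}$ vanishes by parity.

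\subsection{Possible improvements}
We obtain no lower bound on the number of resonances when there is no gap value with $\mathbf n_\gamma\neq0$. We do not know whether $C^3$ can be lowered to $C^1$ in case~(B). We also do not construct projectors modulo $\OO(h^\infty)$, so the description of resonant states in~\cite[Theorem~4]{Dy15} is not extended here.

\subsection{Structure of the paper}
\begin{itemize}
\item \S\S\ref{s:prelim}--\ref{s:framework} collect standard tools and the assumptions at infinity.
\item \S\ref{s:nh} studies the classical flow and the cocycle $M_t$.
\item \S\S\ref{s:calculus}--\ref{s:projectors} develop a calculus at $K$ and construct the projectors.
\item \S\ref{s:resolvent} proves Theorem~\ref{t:gaps}.
\item \S\S\ref{s:trace}--\ref{s:weyl} prove a trace formula and then Theorem~\ref{t:weyl}.
\item Appendix~\ref{s:example} gives examples.
\end{itemize}

\section{Semiclassical preliminaries}\label{s:prelim}

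Our notation follows~\cite{Zw} and~\cite[\S3]{Dy15}. In particular, $\Psi^{\comp}$ denotes compactly microlocalized pseudodifferential operators with classical symbols. The superscript $w$ denotes Weyl quantization with Planck constant $1$.

\subsection{Wave packets}\label{s:packets}
Let $X$ be a closed Riemannian manifold. Fix $\chi\in C_0^\infty(\mathbb R;[0,1])$ with small support and equal to $1$ near $0$. For $\rho=(x,\xi)\in T^*X$, define $e_\rho:L^2(T_xX)\to L^2(X)$ by
$$
(e_\rho\phi)(\exp_xv)=h^{-n/4}\chi(|v|)j_x(v)^{-1/2}e^{i\xi\cdot v/h}\phi(h^{-1/2}v),
$$
where $j_x$ is the Jacobian of $\exp_x$. A \emph{packet at $\rho$} is a function $e_\rho\phi+\OO(h^\infty)_{C^\infty}$ whose \emph{profile} $\phi=\phi(h)$ is bounded in $\mathscr S(T_xX)$. For such profiles, $e_\rho^*e_\rho\phi=\phi+\OO(h^\infty)$. Normal coordinates identify $T_\rho(T^*X)$ with $T_xX\oplus T_x^*X$, so that functions on $T_\rho(T^*X)$ can be quantized to act on profiles. Fix a Riemannian metric on $T^*X$ and put
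$$
\langle\rho-\rho'\rangle_h:=1+h^{-1/2}\dist(\rho,\rho').
$$
The following standard facts come from stationary phase; see~\cite{CR,GUW}. They hold uniformly for centers in compact sets and profiles in bounded subsets of $\mathscr S$. In them, $\psi$ denotes a bounded profile depending linearly on $\phi$.
\begin{prop}\label{l:packets}
1. If $e,e'$ are packets at $\rho,\rho'$, then $\langle e,e'\rangle=\OO(\langle\rho-\rho'\rangle_h^{-\infty})$.

2. If $B$ is pseudodifferential with principal symbol $b$, then
$$
Be_\rho\phi=e_\rho\big(b(\rho)\phi+h^{1/2}(db(\rho))^w\phi+h\psi\big)+\OO(h^\infty).
$$

3. If $B$ is a compactly microlocalized Fourier integral operator associated to a canonical transformation $\varkappa$, and $\mathcal M$ is a metaplectic operator quantizing $d\varkappa(\rho)$, then
$$
Be_\rho\phi=e_{\varkappa(\rho)}(c\mathcal M\phi+h^{1/2}\psi)+\OO(h^\infty),
$$
where $c$ is a bounded scalar independent of $\phi$. This also holds, with $|c|=1$ and uniformly for bounded $t$, when $B=e^{-itP/h}$ and $P=P^*\in\Psi^{\comp}$.
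\end{prop}
We need an exact comparison of packets at nearby points. Use normal coordinates at $x$, and trivialize $TX$ and $T^*X$ near $x$ by radial parallel transport. In these coordinates write $\rho'=\rho+\epsilon w$, with $\epsilon=h^{1/2}$ and $w=(w_x,w_\xi)$. The map $F(x',v)=\exp_{x'}^{-1}(v)$ equals $v-x'$ up to terms of third order. From the definition, $e_\rho^*e_{\rho'}$ is a unimodular constant times the operator
\begin{equation}\label{e:Theta}
\begin{gathered}
\Theta(\epsilon,w)\phi(v)=\mathcal J(\epsilon w_x,\epsilon v)\exp\big(iw_\xi\cdot v'+i\epsilon^{-1}\xi\cdot(v'-v+w_x)\big)\phi(v'),\\
v':=\epsilon^{-1}F(\epsilon w_x,\epsilon v)=v-w_x+\OO\big(\epsilon^2(|v|+|w|)^3\big).
\end{gathered}
\end{equation}
Here $\mathcal J\in C_0^\infty$ and $\mathcal J(0,0)=1$. This formula is smooth in $\epsilon$ across $\epsilon=0$, and $W_w:=\Theta(0,w)$ is the phase space translation by $w$. In particular, for bounded $w$,
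\begin{equation}\label{e:shift}
e_{\rho+h^{1/2}w}\phi=e^{i\theta}e_\rho W_w\phi+\OO(h^{1/2})_{L^2},
\end{equation}
with $\theta\in\mathbb R$ independent of $\phi$. With $\mathcal I\phi(v)=\phi(-v)$, we also have
\begin{equation}\label{e:parity}
\Theta(-\epsilon,-w)=\mathcal I\,\Theta(\epsilon,w)\,\mathcal I.
\end{equation}

Let $\mathbf g(v)=\pi^{-n/4}e^{-|v|^2/2}$, and give $T^*X$ the measure $(2\pi h)^{-n}d\rho$. By Plancherel's formula in $\xi$, the squared $L^2$ norm of $\rho\mapsto\langle u,e_\rho\mathbf g\rangle$ is $\int_Xb_h|u|^2$, where $b_h=1+\OO(h)_{C^\infty}$. Thus
$$
\mathcal Tu(\rho):=\langle u,\mathbf e_\rho\rangle,\qquad \mathbf e_\rho:=b_h^{-1/2}e_\rho\mathbf g,
$$
defines an isometry $L^2(X)\to L^2(T^*X)$. For an operator $Y$, the integral kernel of $\mathcal TY\mathcal T^*$ is $k_Y(\rho',\rho)=\langle Y\mathbf e_\rho,\mathbf e_{\rho'}\rangle$. If $u$ is compactly microlocalized, then $\mathcal Tu=\OO(h^\infty)$ in $L^2$ outside any neighborhood of $\WFh(u)$. For this reason kernel bounds are only needed on compact sets.

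\subsection{Determinants and winding numbers}
For $Z$ of trace class, put $\det_2(1+Z)=e^{-\Tr Z}\det(1+Z)$. Then~\cite[Chapter~9]{Si}
\begin{equation}\label{e:det}
\begin{gathered}
|{\det}_2(1+Z)|\leq e^{\|Z\|_{\HS}^2/2},\\
{\det}_2\big((1+Z)(1+Z')\big)={\det}_2(1+Z)\,{\det}_2(1+Z')\,e^{-\Tr ZZ'}.
\end{gathered}
\end{equation}
Let $G(E)$, $E\in I$, be invertible operators with $G(E)-1$ continuous in trace norm. Denote by $\wind G$ the increment of $(2\pi)^{-1}\arg\det_2G(E)$ over $I$. It does not change if the Hilbert norm is replaced by an equivalent one.
\begin{lemm}\label{l:homotopy}
Let $G_0,G_1$ be two such families, with $G_t=(1-t)G_0+tG_1$ invertible for all $t\in[0,1]$ and $E\in I$. Assume that $\|G_t^{-1}\|\leq C$ and $\|G_t-1\|_{\HS}^2\leq C\eta$ for $E\in\partial I$. Then $\wind G_0-\wind G_1=\OO(\eta)$.
\end{lemm}
\begin{proof}
The argument of $\det_2G_t(E)$ has zero increment around the boundary of $[0,1]\times I$. For $E\in\partial I$, we have
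$\partial_t\log\det_2G_t=\Tr\big(G_t^{-1}(1-G_t)(G_1-G_0)\big)=\OO(\eta)$.
\end{proof}
We also use the following consequence of Jensen's formula and the Borel--Carath\'eodory inequality; see~\cite[\S3.9]{Ti}.
\begin{lemm}\label{l:jensen}
Let $F$ be holomorphic in a fixed open rectangle containing $0$, with $|F|\leq e^\eta$ and $|F(0)|\geq e^{-\eta}$. In a fixed compact subset, $F$ has $\OO(\eta)$ zeros, and the increment of $\arg F$ along any segment without zeros is $\OO(\eta)$.
\end{lemm}

\section{Abstract framework near infinity}\label{s:framework}

\subsection{General assumptions}\label{s:assumptions}
These are the assumptions of~\cite[\S4.1]{Dy15}. They are verified in~\cite[\S\S4.3--4.4]{Dy15}, with any $C_0$, for Schr\"odinger operators on $\mathbb R^n$ and for even asymptotically hyperbolic manifolds.
\begin{enumerate}
\item $X$ is an $n$-dimensional manifold with a volume form. The operators $\mathcal P(\omega)\in\Psi^k(X)$ are properly supported and holomorphic in a simply connected domain $\Omega$, and $\Omega\cap\mathbb R$ is an interval containing $[\alpha_0,\alpha_1]$.
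\item The Hilbert spaces $\mathcal H_1,\mathcal H_2$ lie between $H^{N_0}_{h,\comp}$ and $H^{-N_0}_{h,\loc}$ for some $N_0$, with polynomially bounded embeddings. The operator $\mathcal P(\omega):\mathcal H_1\to\mathcal H_2$ is uniformly bounded, and it is Fredholm of index zero for
\begin{equation}\label{e:region}
\Re\omega\in[\alpha_0,\alpha_1],\qquad|\Im\omega|\leq C_0h.
\end{equation}
\item There is a bounded open set $\mathcal U'\subset T^*X$ with the following properties. Compactly supported elements of $\Psi^{\comp}$ microlocalized in $\mathcal U'$ are uniformly bounded $L^2\to\mathcal H_j$ and $\mathcal H_j\to L^2$. For real $\omega$, $\mathcal P(\omega)$ is self-adjoint microlocally in $\mathcal U'$. For $\rho\in\mathcal U'$, its principal symbol has exactly one zero $\omega=p(\rho)$ in $\Omega$; this zero is real and the $\omega$-derivative there is negative.
\item There is an open set $\mathcal U\Subset\mathcal U'$ such that each flow segment of $H_p$ in $\mathcal U'$ with endpoints in $\overline{\mathcal U}$ lies in $\overline{\mathcal U}$. Let $\Gamma_\pm$ be the set of $\rho$ with $\varphi^{\mp t}\rho\in\overline{\mathcal U}$ for all $t\geq0$, and put $K=\Gamma_+\cap\Gamma_-$. The set $K\cap p^{-1}([\alpha_0,\alpha_1])$ is nonempty and contained in $\mathcal U$.
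\item For some compactly supported $\mathcal Q\in\Psi^{\comp}$ with $\WFh(\mathcal Q)\subset\mathcal U$, the inverse $(\mathcal P(\omega)-i\mathcal Q)^{-1}$ is $\OO(h^{-1})$ in~\eqref{e:region}. If $(\rho,\rho')\in\mathcal U'\times\mathcal U'$ lies in the wavefront set of this inverse, then a forward flow segment in $\mathcal U'$ leads from the source $\rho$ to $\rho'$.
\end{enumerate}
The multiplicity of a resonance is $(2\pi i)^{-1}\Tr\oint\mathcal P^{-1}\partial_\omega\mathcal P\,d\omega$.

\subsection{Consequences of the assumptions}
Below, $\omega$ satisfies~\eqref{e:region} and all families of functions are polynomially bounded in $h$. We quote~\cite[Lemmas~4.1--4.6]{Dy15}.
\begin{prop}\label{l:framework}
1. For each neighborhood of $K$, the backward trajectories of all points of $\Gamma_+$ sufficiently close to $K$ stay in that neighborhood.

2. There are compactly supported $P,\mathcal S(\omega)\in\Psi^{\comp}$ such that $P^*=P$, $\mathcal S$ is holomorphic in $\omega$, and, microlocally near $\mathcal U$, $P$ has principal symbol $p$, $\mathcal S$ is elliptic, and
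$\mathcal P(\omega)=\mathcal S(\omega)(P-\omega)\mathcal S(\omega)+\OO(h^\infty)$.

3. If $\mathcal P(\omega)\tilde u=f$ and $\WFh(f)\subset\mathcal U$, then the backward trajectory of each point of $(\WFh(\tilde u)\cap\mathcal U)\setminus\Gamma_+$ meets $\WFh(f)$.

4. For each neighborhood $W\subset\mathcal U$ of $K\cap p^{-1}([\alpha_0,\alpha_1])$ and each $f\in\mathcal H_2$, there is $v$ with $\|v\|_{\mathcal H_1}\leq Ch^{-1}\|f\|_{\mathcal H_2}$ and $\WFh(f-\mathcal P(\omega)v)\subset W$.

5. If $B\in\Psi^{\comp}$ is compactly supported and elliptic on $K\cap p^{-1}([\alpha_0,\alpha_1])$, then
\begin{equation}\label{e:observe}
\|\tilde u\|_{\mathcal H_1}\leq C\|B\tilde u\|_{L^2}+Ch^{-1}\|\mathcal P(\omega)\tilde u\|_{\mathcal H_2}.
\end{equation}
\end{prop}
Let $B\in\Psi^{\comp}$ be compactly supported with $\WFh(B)\subset\mathcal U\setminus\Gamma_+$. The backward trajectories from $\WFh(B)$ leave $\overline{\mathcal U}$ in bounded time and do not return, so they miss a neighborhood $W'$ of $K$. Put $W=W'\cap\mathcal U$. If $\mathcal P(\omega)\tilde u=f_1+f_2$ and $\WFh(f_2)\subset W$, we apply part~4 to $f_1$ and part~3 to $\tilde u-v$ to get
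\begin{equation}\label{e:outgoing}
\|B\tilde u\|_{L^2}\leq Ch^{-1}\|f_1\|_{\mathcal H_2}+\OO(h^\infty).
\end{equation}

We may assume that $\WFh(\mathcal S)\subset\mathcal U'$. The operators constructed below interact with $\mathcal H_j$ only through $\mathcal S$. We therefore regard them as acting on a closed Riemannian manifold, still called $X$, which contains the supports of $P$ and $\mathcal S$ and has the given volume form there. From now on $p$ is the principal symbol of $P$, and
$$
U(t):=e^{-itP/h},\qquad D_E:=(P-E)/h,\qquad \dot Y:=\tfrac ih[P,Y].
$$
Smooth functions of $P$ are pseudodifferential operators.

\section{Normally hyperbolic trapped sets}\label{s:nh}

\subsection{Dynamical assumptions}\label{s:dynamics}
We assume that for some open interval $J\supset[\alpha_0,\alpha_1]$:
\begin{enumerate}
\item $K^\circ:=K\cap p^{-1}(J)$ is a symplectic $C^1$ submanifold of $\mathcal U$ of dimension $2m=2(n-d)$, where $d\geq1$;
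\item the symplectic complement $\mathcal V$ of $TK^\circ$ has a continuous invariant splitting $\mathcal V_+\oplus\mathcal V_-$, and there are $0<\nu_{\min}\leq\nu_{\max}$ such that for all $\varepsilon>0$, $t\geq0$, and $y\in\mathcal V_\pm$,
$$
C_\varepsilon^{-1}e^{-(\nu_{\max}+\varepsilon)t}|y|\leq|d\varphi^{\mp t}y|\leq C_\varepsilon e^{-(\nu_{\min}-\varepsilon)t}|y|.
$$
\end{enumerate}
Definition~\ref{d:gap} and the regularity in case~(B) refer to $K^\circ$. Since the flow is symplectic, $\mathcal V_\pm$ are Lagrangian in $\mathcal V$. Thus $\mathcal V(\kappa)\simeq T^*(\mathcal V_+(\kappa))$, and $M_t$ is a metaplectic operator quantizing $d\varphi^t|_{\mathcal V}$. Since $H_p$ is tangent to $K^\circ$, the form $dp$ vanishes on $\mathcal V$. We write $d\kappa$ for $d\Vol_\sigma$.

Fix compact intervals $[\alpha_0,\alpha_1]\subset J_0\subset J_1\subset J_2\subset J$, each in the interior of the next, and put $K_j=K\cap p^{-1}(J_j)$. These sets are compact and invariant. For $j=0,1$, take $\chi_j\in C_0^\infty(\operatorname{int}J_j;[0,1])$, with $\chi_0=1$ near $[\alpha_0,\alpha_1]$ and $\chi_1=1$ near $J_0$. We abbreviate $\chi_1(p)$ to $\chi_1$.

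\subsection{Cones}
Decompose $w\in T_\kappa(T^*X)$ as $z+y_++y_-$, where $z\in T_\kappa K$ and $y_\pm\in\mathcal V_\pm$. For $\rho$ near $K_0$, choose a nearest point $\kappa(\rho)\in K$ measurably, write $\rho=\kappa(\rho)+w$, and put
$$
\dd_\pm(\rho):=|y_\pm|,\qquad \dd:=\max(\dd_+,\dd_-),\qquad \mathcal C:=\{\dd_-\geq\dd_+\}.
$$
Then $\dd$ is comparable to $\dist(\cdot,K)$. For any other representation $\rho=\kappa+w$ with $\kappa\in K$, we have, uniformly as $w\to0$,
\begin{equation}\label{e:dpm}
\dd_\pm(\rho)=|y_\pm|+o(|w|).
\end{equation}
Indeed, $\kappa(\rho)-\kappa$ is $\OO(|w|)$ and lies within $o(|w|)$ of $T_\kappa K$, and the splitting is continuous.
\begin{lemm}\label{l:cones}
Let $0<\nu_0<\nu_{\min}$. There are $T,c,C_1>0$ such that the following holds for small $\delta>0$, with $\lambda=e^{\nu_0T}$. If $p(\rho')\in J_0$, $0<\dd(\rho')\leq\delta$, and $\dist(\rho,\varphi^{-T}\rho')\leq c\,\dd(\rho')$, then $\dd(\rho)\leq C_1\dd(\rho')$ and:
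\begin{enumerate}
\item if $\rho'\in\mathcal C$, then $\rho\in\mathcal C$ and $\dd(\rho)\geq\lambda\dd(\rho')$;
\item if $\rho\notin\mathcal C$, then $\dd(\rho)\leq\dd(\rho')/\lambda$.
\end{enumerate}
Moreover, the closure of $\mathcal C_\delta:=\mathcal C\cap p^{-1}(J_0)\cap\{\delta\leq\dd\leq C_1\delta\}$ lies in $\mathcal U\setminus\Gamma_+$.
\end{lemm}
\begin{proof}
Take $T$ so large that $\|d\varphi^{\mp T}|_{\mathcal V_\pm}\|\leq(2\lambda)^{-1}$. Linearize $\varphi^{-T}$ at $\kappa(\rho')$ and use~\eqref{e:dpm}. For small $c$ and $\dd(\rho')\leq\delta_0\ll1$, this gives $\dd(\rho)\leq C_1\dd(\rho')$ and
$$
\dd_+(\rho)\leq\frac{\dd_+(\rho')+\dd(\rho')}{2\lambda},\qquad
\dd_-(\rho)\geq2\lambda\dd_-(\rho')-\frac{\dd(\rho')}{2\lambda}.
$$
These inequalities imply (1) and (2). Now let $\delta\ll\delta_0$ and $\rho\in\overline{\mathcal C_\delta}$. Applying (1) to a nearby point of $\mathcal C_\delta$, we see that $\varphi^{-T}\rho\in\mathcal C\setminus K$. By iteration, $\dd(\varphi^{-jT}\rho)>\delta_0$ for some $j$. For small $\delta$, part~1 of Proposition~\ref{l:framework} then shows that $\rho\notin\Gamma_+$.
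\end{proof}

\subsection{The linear model}\label{s:model}
For the rest of the paper, fix a gap value $\gamma\in[0,C_0)$ and integers
\begin{equation}\label{e:integers}
k_0>C_0/\nu_{\min},\qquad\ell=k_0+d,\qquad N=2\ell+2n+4.
\end{equation}
For $\kappa\in K_1$, let $\HH=\HH_\kappa$ be the Hilbert space of functions on $\mathcal V_+(\kappa)$ with
$$
\|\phi\|_{\HH}^2=\sum_{j\leq\ell}\|\langle y\rangle^{-N}\nabla^j\phi\|_{L^2}^2.
$$
By interpolation on unit cubes, the terms $j=0,\ell$ alone give an equivalent norm. Define $\HH^+\subset\HH$ in the same way, with $\ell+1$ and $N-1$ in place of $\ell$ and $N$.

The space $\HH$ contains the polynomials of degree less than $k_0$ and embeds in $C^{k_0}_{\loc}$. Let $\tau\phi$ be the component in $\bigoplus_{k<k_0}\mathcal F_k'$ of the Taylor polynomial of $\phi$ at $0$. Since $\mathcal F_k'=0$ for $k\geq k_0$, this is a continuous family of idempotents on $\HH$ of rank $\mathbf n_\gamma$. It commutes with $M_t$.
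\begin{lemm}\label{l:model}
There is $c_0>0$ such that, in the operator norm on $\HH$ and for $t\geq0$,
$$
\|M_t(1-\tau)\|\leq Ce^{-(\gamma+3c_0)t},\quad
\|M_t\tau\|\leq Ce^{-3c_0t},\quad
\|M_{-t}\tau\|\leq Ce^{(\gamma-3c_0)t}.
$$
\end{lemm}
\begin{proof}
On polynomials, use Definition~\ref{d:gap} and the fact that $\mathcal B_k\subset(0,\infty)$. It remains to consider $\phi$ whose Taylor polynomial of degree $k_0-1$ vanishes. Then $|\phi(y)|\leq C|y|^{k_0}\|\phi\|_{\HH}$ for $|y|\leq1$. Let $\theta=\|(d\varphi^t|_{\mathcal V_+})^{-1}\|$ and take $t$ so large that $\theta\leq1$. Changing variables, we get
\begin{align*}
\|\langle y\rangle^{-N}M_t\phi\|_{L^2}&=\|\langle d\varphi^ty\rangle^{-N}\phi\|_{L^2}
\leq\theta^{k_0}\big\||y|^{-k_0}\langle y\rangle^{k_0-N}\phi\big\|_{L^2}\leq C\theta^{k_0}\|\phi\|_{\HH},\\
\|\langle y\rangle^{-N}\nabla^\ell M_t\phi\|_{L^2}&\leq C\theta^\ell\|\phi\|_{\HH}.
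\end{align*}
Since $k_0\nu_{\min}>\gamma$, this finishes the proof.
\end{proof}
For a family $B=B_\kappa$ of Hermitian forms, put $(\alpha_tB)_\kappa(\phi)=B_{\varphi^t\kappa}(M_t\phi)$ and $\dot B=\partial_t\alpha_tB|_{t=0}$. Note that
\begin{equation}\label{e:average}
B=\int_0^{T_1}e^{2bt}\alpha_tB_0\,dt\quad\Longrightarrow\quad
\dot B=-2bB+e^{2bT_1}\alpha_{T_1}B_0-B_0.
\end{equation}
Define $B''$ by this integral with $B_0=\|(1-\tau)\phi\|^2_{\HH}$ and $b=\gamma+2c_0$. Define $B'_+$ and $B'_-$ using $B_0=\|\tau\phi\|_{\HH}^2$, with $b=2c_0$ and $b=\gamma-2c_0$ respectively. Each of these forms is comparable to its $B_0$. For a large fixed $T_1$, Lemma~\ref{l:model} gives
\begin{equation}\label{e:lyapunov}
\dot B''\leq-2(\gamma+2c_0)B'',\qquad
\dot B'_+\leq-4c_0B'_+,\qquad
\dot B'_-\geq-2(\gamma-2c_0)B'_-.
\end{equation}

\section{Calculus at the trapped set}\label{s:calculus}

\subsection{Operators and symbols}
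Put
$$
\rr(\rho):=1+h^{-1/2}\min(\dist(\rho,K_1),1),\qquad\|u\|_k:=\|\rr^k\mathcal Tu\|_{L^2},
$$
and let $\YY_k$ be $L^2(X)$ with the norm $\|\cdot\|_k$. We have $\rr(\rho')\leq\rr(\rho)\langle\rho-\rho'\rangle_h$, and $\rr\circ\varphi^t$ is comparable to $\rr$ for bounded $t$. By Proposition~\ref{l:packets},
\begin{equation}\label{e:kernel-U}
k_{U(t)}(\rho',\rho)=\OO(\langle\rho'-\varphi^t\rho\rangle_h^{-\infty}).
\end{equation}
Schur's test shows that elements of $\Psi^{\comp}$, smooth functions of $P$, and $U(t)$ for $|t|\leq1$ are bounded on $\YY_k$ uniformly in $h$. (Each of them is a multiple of the identity plus a compactly microlocalized operator.) By the group property,
\begin{equation}\label{e:group}
\|U(t)\|_{\YY_k\to\YY_k}\leq C_ke^{C_k|t|},\qquad t\in\mathbb R.
\end{equation}

Let $\LL$ be the class of compactly microlocalized families $Y$ with
$$
k_Y(\rho',\rho)=\OO\big(\langle\rho-\rho'\rangle_h^{-\infty}\rr(\rho)^{-\infty}\big).
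$$
This is an algebra. It is closed under adjoints, multiplication by pseudodifferential operators, and conjugation by $U(t)$. Its elements are of trace class, are microlocalized on $K_1\times K_1$, and are uniformly bounded $\YY_{-k}\to\YY_k$ for every $k$. Since $\{\rr\leq R\}$ has symplectic volume $\OO(R^{2d}h^d)$ for $R\leq h^{-1/2}$, we also have $\|Y\|_{\HS}^2=\OO(h^{-m})$.

A \emph{symbol} is a continuous family $a_\kappa\in\mathscr S(\mathcal V(\kappa))$, $\kappa\in K_1$. It is \emph{interior} if it vanishes near $p^{-1}(\partial J_1)$. We identify $a_\kappa$ with its Weyl quantization, which is an operator on $L^2(\mathcal V_+(\kappa))$ with Schwartz kernel in $\mathscr S$. Products, adjoints, and positivity refer to these operators. The flow acts by
$$
(\alpha_ta)_\kappa=a_{\varphi^t\kappa}\circ d\varphi^t=M_t^{-1}a_{\varphi^t\kappa}M_t,
$$
in agreement with its action on forms. We call $a$ \emph{differentiable} if $\partial_t\alpha_ta=\alpha_t\dot a$ for some symbol $\dot a$.

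The splitting $T_\kappa K\oplus\mathcal V(\kappa)$ gives a metaplectic identification of the space of profiles with $L^2(\mathbb R^m)\otimes L^2(\mathcal V_+(\kappa))$. An operator $Y\in\LL$ \emph{has symbol $a$} if $a$ is interior and
$$
Ye_\kappa\phi=e_\kappa(1\otimes a_\kappa)\phi+o(1)_{L^2},
$$
uniformly for $\kappa\in K_1$ and $\phi$ in bounded subsets of $\mathscr S$.

Choose positive quadratic forms $q_\kappa$ on $T_\kappa K$ which are compatible with the symplectic form and continuous in $\kappa$; in case~(B), choose them $C^2$. Then $2^me^{-q_\kappa}$ is the Weyl symbol of the projector $\mathbf g_\kappa\mathbf g_\kappa^*$ onto a normalized Gaussian $\mathbf g_\kappa$. For interior $a$, put
\begin{equation}\label{e:Op}
\Op(a):=(2\pi h)^{-m}\int_{K_1}e_\kappa(\mathbf g_\kappa\mathbf g_\kappa^*\otimes a_\kappa)e_\kappa^*\,d\kappa.
\end{equation}
\begin{prop}\label{l:calculus}
1. $\Op(a)\in\LL$ has symbol $a$. Its $L^2$ norm is bounded by a fixed Schwartz seminorm of $a$, maximized over $K_1$. If $a\geq0$, then $\Op(a)\geq0$.

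2. If $Y$ has symbol $0$, then $\|Y\|_{\YY_{-k}\to\YY_k}=o(1)$ for all $k$, and $\|Y\|_{\HS}^2=o(h^{-m})$.

3. If $Y,Y'$ have symbols $a,a'$ and $f$ is smooth, then $YY'$, $Y^*$, $f(P)Y$, and $U(-t)YU(t)$ have symbols $aa'$, $a^*$, $f(p)a$, and $\alpha_ta$. The last statement is uniform for bounded $t$.

4. If $a$ is interior and differentiable, there is $Y\in\LL$ with symbol $a$ such that $\dot Y\in\LL$ has symbol $\dot a$.

5. If $\theta$ is continuous and compactly supported, then $\mathcal T^*\chi_1\theta(\rr)\mathcal T$ lies in $\LL$ and has a symbol.
\end{prop}
\begin{proof}
1. Positivity is clear. The kernel bound follows from part~1 of Proposition~\ref{l:packets}, and the norm bound from Schur's test. When~\eqref{e:Op} is applied to $e_\kappa\phi$, the integrand at $\kappa'$ is $\OO(\langle\kappa-\kappa'\rangle_h^{-\infty})$. Parametrize $\kappa'=\kappa+h^{1/2}z+o(h^{1/2})$, with $z\in T_\kappa K$, and use~\eqref{e:shift}. The profile of the result tends to
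$$
(2\pi)^{-m}\int_{T_\kappa K}W_z(\mathbf g_\kappa\mathbf g_\kappa^*\otimes a_\kappa)W_z^*\phi\,dz=(1\otimes a_\kappa)\phi.
$$

2. By~\eqref{e:shift}, $Y\mathbf e_\rho=o(1)$ when $\rr(\rho)$ is bounded. Hence $k_Y\to0$ uniformly. Interpolating, we see that all the bounds defining $\LL$ hold with constants $o(1)$.

3. For the adjoint, apply part~2 to $Y-\Op(a)$. The rest follows from the definition and Proposition~\ref{l:packets}.

4. Take $Y=\int_0^1U(-t)\big(\Op(a)-(1-t)\Op(\dot a)\big)U(t)\,dt$. Integration by parts shows that its symbol is $a$. It also shows that $\dot Y\in\LL$, with symbol $\alpha_1a-a+\dot a-\int_0^1\alpha_t\dot a\,dt=\dot a$.

5. The kernel bound is proved as in part~1. By~\eqref{e:shift}, this operator acts on profiles, in the limit, as the anti-Wick quantization of $\chi_1\theta(1+\dist(w,T_\kappa K))$. Its Weyl symbol is the convolution of this function with a Gaussian, which is a Schwartz function of $y_++y_-$ alone.
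\end{proof}

\subsection{Hilbert--Schmidt estimates}
In case~(B) of Theorem~\ref{t:weyl}, put $\eta:=h^{1-m}$. In case~(A), $\eta$ denotes a function which is $o(h^{-m})$; it will be increased finitely many times.

Fix a small $t_0>0$ and put
$$
\psi_0(\lambda)=\frac1{t_0}\int_0^{t_0}e^{-it\lambda}\,dt,\qquad
\psi_1(\lambda)=i\int_0^{t_0}\Big(1-\frac t{t_0}\Big)e^{-it\lambda}\,dt.
$$
Then
\begin{equation}\label{e:psi}
1=\psi_0(D_E)+\psi_1(D_E)D_E.
\end{equation}
\begin{lemm}\label{l:HS}
Let $E\in\partial I$ and $Y\in\LL$. The operators $\psi_j(D_E)Y$ and $Y\psi_j(D_E)$ have Hilbert--Schmidt norm $\OO(\eta^{1/2})$ from $\YY_{-N}$ to $\YY_N$. On $L^2$, we have $\|\langle D_E\rangle^{-1}Y\|_{\HS}=\OO(\eta^{1/2})$.
\end{lemm}
\begin{proof}
Let $\psi$ be one of $\psi_j,\bar\psi_j$, and let $e$ be a packet at $\rho$. By Proposition~\ref{l:packets},
$$
|\langle U(t)e,U(t')e\rangle_{\YY_N}|\leq C\rr(\rho)^{2N}\langle\varphi^t\rho-\varphi^{t'}\rho\rangle_h^{-2}.
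$$
Integrating in $t,t'$ gives $\|\psi(D_E)e\|_N^2\leq C\mathsf h\,\rr(\rho)^{2N}$ with $\mathsf h=1$. Where $|H_p|$ is bounded below and $t_0$ is small, we have $\dist(\varphi^t\rho,\varphi^{t'}\rho)\geq c|t-t'|$, so there we may take $\mathsf h=h^{1/2}$. Next,
$$
\frac{p(\rho)-E}{h^{1/2}}\psi(D_E)e=h^{1/2}D_E\psi(D_E)e-\psi(D_E)\frac{P-p(\rho)}{h^{1/2}}e.
$$
The operator $D_E\psi(D_E)$ is bounded on $\YY_N$, by integration by parts in $t$. The function $h^{-1/2}(P-p(\rho))e$ is again a packet at $\rho$. Therefore
\begin{equation}\label{e:local}
\|\psi(D_E)e\|_N^2\leq C\mathsf h\,\rr(\rho)^{2N}\big\langle h^{-1/2}(p(\rho)-E)\big\rangle^{-2}.
\end{equation}

Let $W$ be a small neighborhood of $K_1$ and $N'=N+n+2$. Modulo $\OO(h^\infty)$ in trace norm, $\psi(D_E)Y$ is the product of $\psi(D_E)\mathcal T^*\mathbf 1_W\rr^{-N'}$ and the operator $\rr^{N'}\mathcal TY$, which is bounded $\YY_{-N}\to L^2$. The squared Hilbert--Schmidt norm of the first factor is
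$$
(2\pi h)^{-n}\int_W\|\psi(D_E)\mathbf e_\rho\|_N^2\,\rr(\rho)^{-2N'}d\rho.
$$
Insert~\eqref{e:local} and the bound $\rr(\rho)^{-2n-4}\leq Ch^{-m}\int_{K_2}\langle\rho-\kappa\rangle_h^{-2n-4}d\kappa$. Replacing $p(\rho)$ by $p(\kappa)$ costs a factor $\langle\rho-\kappa\rangle_h^2$. After integration in $\rho$, we obtain the bound
$$
Ch^{-m}\int_{K_2}\Big(\mathsf h\big\langle h^{-1/2}(p(\kappa)-E)\big\rangle^{-2}+h\Big)\,d\kappa,
$$
where the term $h$ accounts for the region in which $p$ is away from $E$. In case~(A), take $\mathsf h=1$; the integral tends to zero by dominated convergence. In case~(B), take $\mathsf h=h^{1/2}$. Since $dp|_{\mathcal V}=0$, $E$ is a regular value of $p|_K$, and the integral is $\OO(h)$.

The operator $\mathcal T\mathcal T^*$ is bounded on the weighted spaces, so $\YY_{-N}$ is dual to $\YY_N$ with uniform constants. The bound for $Y\psi_j(D_E)$ thus follows by taking adjoints. The last statement follows from~\eqref{e:psi}.
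\end{proof}

\section{The approximate projectors}\label{s:projectors}

\subsection{Construction of \texorpdfstring{$\Pi$}{Pi}}
The Taylor projector $\tau$ is not a symbol, so we approximate it by one.
\begin{lemm}\label{l:varpi}
For each small $\delta_1>0$ there is an even differentiable symbol $\varpi$ of rank $\mathbf n_\gamma$ such that $\varpi^2=\varpi$ and
$\|\varpi-\tau\|_{\HH\to\HH}+\|\dot\varpi\|_{\HH\to\HH}\leq\delta_1$.
\end{lemm}
\begin{proof}
The operator $\tau$ has finite rank, and $\mathscr S$ is dense in $\HH$ and in its dual. By a partition of unity on $K_1$, there is a symbol $b_0$ as close to $\tau$ as we wish. Since $\tau$ commutes with the reflection $y\mapsto-y$, we can symmetrize $b_0$ to make it even. Put $b=\int_0^1\alpha_tb_0\,dt$. Since $\alpha_t\tau=\tau$, both $b-\tau$ and $\dot b=\alpha_1b_0-b_0$ are small. Now take
$$
\varpi:=\frac1{2\pi i}\oint_{|z-1|=1/2}(z-b)^{-1}dz
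=b\Big(\frac1{2\pi i}\oint_{|z-1|=1/2}z^{-2}(z-b)^{-1}dz\Big)b.
$$
The second formula shows that $\varpi$ is a differentiable symbol, and the first gives the estimates. Nearby idempotents have the same rank.
\end{proof}
The constant $\delta_1$ is fixed in~\S\ref{s:measure}. By Proposition~\ref{l:calculus}, we can choose $\Pi\in\LL$ with symbol $\chi_1\varpi$ such that $\dot\Pi\in\LL$ has symbol $\chi_1\dot\varpi$. Put
$$
V:=i[\dot\Pi,\Pi]\in\LL.
$$
Differentiating $\varpi^2=\varpi$ gives $[[\dot\varpi,\varpi],\varpi]=\dot\varpi$. Since $[D_E,\Pi]=-i\dot\Pi$,
\begin{equation}\label{e:kato}
\text{the symbols of }\ \Pi^2-\Pi\ \text{ and }\ [D_E+V,\Pi]\ \text{ vanish on }K_0.
\end{equation}

\subsection{A self-adjoint version}\label{s:A}
The $L^2$-orthogonal projector onto the range of $\varpi$ is
$$
\varpi_\perp=\varpi(\varpi+\varpi^*-1)^{-1}\varpi^*.
$$
The inverse exists since $(\varpi+\varpi^*-1)^2=1-(\varpi-\varpi^*)^2\geq1$. Thus $\varpi_\perp$ is an even differentiable symbol.

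In case~(A), put $\varpi_1=\varpi_\perp$. Let $A$ be the real part of an operator given by part~4 of Proposition~\ref{l:calculus} for the symbol $\chi_1\varpi_1$.

In case~(B), the bundle $\mathcal V$ is $C^2$. Approximate $\varpi_\perp$ in the Schwartz topology by a real even function which is $C^2$ in $\kappa$ with values in $\mathscr S(\mathcal V(\kappa))$. Then take its Riesz projector, as in Lemma~\ref{l:varpi}. In a $C^2$ symplectic frame of $\mathcal V$, the Weyl product does not depend on $\kappa$. We therefore get an even $C^2$ family of orthogonal projectors $\varpi_1$, of rank $\mathbf n_\gamma$ and as close to $\varpi_\perp$ as we wish. Put $A=\Op(\chi_1\varpi_1)$.
\begin{lemm}\label{l:A}
In both cases $A=A^*$ has symbol $\chi_1\varpi_1$, and $\dot A\in\LL$. If $\varpi_1$ is close enough to $\varpi_\perp$, then for small $h$ the operators $\Pi_t=(1-t)\Pi+tA$ satisfy
\begin{equation}\label{e:Pi-t}
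\|\chi_0(P)(\Pi_t^2-\Pi_t)\|_{L^2\to L^2}\leq\tfrac1{10},\qquad 0\leq t\leq1.
\end{equation}
\end{lemm}
\begin{proof}
A convex combination of idempotents with the same range is idempotent, so~\eqref{e:Pi-t} follows from Proposition~\ref{l:calculus}. It remains to show that $\dot A\in\LL$ in case~(B). Put $\mathbf b_\kappa=\chi_1\mathbf g_\kappa\mathbf g_\kappa^*\otimes\varpi_1$ and $l=(dp(\kappa))^w$. Modulo $\OO(h^\infty)$,
\begin{align*}
\tfrac ih[P,e_\kappa\mathbf b_\kappa e_\kappa^*]&=e_\kappa\big(ih^{-1/2}[l,\mathbf b_\kappa]+\mathbf b_\kappa'\big)e_\kappa^*,\\
H_p(e_\kappa\mathbf b_\kappa e_\kappa^*)&=e_\kappa\big(-ih^{-1/2}[l,\mathbf b_\kappa]+\mathbf b_\kappa''\big)e_\kappa^*,
\end{align*}
where $H_p$ differentiates in $\kappa$, and $\mathbf b',\mathbf b''$ have kernels bounded in $\mathscr S$. The first line is part~2 of Proposition~\ref{l:packets}. For the second, differentiate~\eqref{e:Theta} at $w=0$ in the direction $h^{-1/2}H_p$. Here $\partial_w\Theta(\epsilon,0)=\partial_w\Theta(0,0)+\OO(\epsilon)$, and $W_{tH_p}=e^{-itl}$ up to a phase.

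Add the two lines and integrate over $K_1$. The $H_p$ term integrates to zero, since $d\kappa$ is invariant. Thus $\dot A=(2\pi h)^{-m}\int e_\kappa(\mathbf b_\kappa'+\mathbf b_\kappa'')e_\kappa^*\,d\kappa+\OO(h^\infty)$, which lies in $\LL$.
\end{proof}

\section{Resolvent estimates}\label{s:resolvent}

We prove Theorem~\ref{t:gaps} together with a version for the perturbed operators
$$
\mathcal P_{t,\beta}(\omega):=\mathcal P(\omega)+h\mathcal S(\omega)Y_{t,\beta}\mathcal S(\omega),\qquad Y_{t,\beta}:=tV+i\beta\Pi.
$$
\begin{prop}\label{l:resolvent}
If $\delta_1$ is small enough, then for all $s\in(\gamma/\nu_{\min},k_0]$ and $L>0$ there are $c,C>0$ such that the following holds for small $h$. Assume that $t\in[0,1]$, $\beta\in[-L,L]$, $\Re\omega\in[\alpha_0,\alpha_1]$, and that $\nu=h^{-1}\Im\omega$ satisfies
\begin{equation}\label{e:nu}
-\gamma-c\leq\nu\leq c,\qquad\nu-\beta\notin(-\gamma+c,-c).
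\end{equation}
Then $\mathcal P_{t,\beta}(\omega)$ is invertible, and with $\mathcal K_{t,\beta}:=h\mathcal S\mathcal P_{t,\beta}^{-1}\mathcal S$,
$$
\|\mathcal P_{t,\beta}^{-1}\|_{\mathcal H_2\to\mathcal H_1}\leq Ch^{-1-s},\qquad
\|\mathcal K_{t,\beta}\|_{\YY_N\to\YY_{-N}}\leq C.
$$
\end{prop}
Taking $t=\beta=0$ and $s=\gamma/\nu_{\min}+\varepsilon/2$, with $\varepsilon$ small, gives~\eqref{e:gaps} in a neighborhood of each gap value. Theorem~\ref{t:gaps} follows by compactness of $\mathcal G$.

To prove the proposition, choose $\nu_0<\nu_{\min}$ and $c\in(0,c_0]$ with $\gamma+c<\min(s\nu_0,C_0)$. We use Lemma~\ref{l:cones} with this $\nu_0$.

\subsection{Reduction to the trapped set}\label{s:reduction}
Assume that $\mathcal P(\omega)\tilde u=h\mathcal Sg+\tilde f$ and $\Im\omega\geq-s\nu_0h$. Put
$$
u=\mathcal S\tilde u,\quad u_1=\chi_0(P)u,\quad
\mathsf N=\|u\|_{-N}+\|g\|_N,\quad\mathsf F=h^{-1-s/2}\|\tilde f\|_{\mathcal H_2}.
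$$
By part~2 of Proposition~\ref{l:framework}, microlocally in $\mathcal U$ we have
\begin{equation}\label{e:equation}
(P-\omega)u=hg+f,\qquad\|f\|_{L^2}\leq Ch^{1+s/2}\mathsf F.
\end{equation}
Since $1-\chi_0(P)$ is $P-\omega$ times a smooth function of $P$, it follows that
\begin{equation}\label{e:elliptic}
u-u_1=\OO\big(h(\mathsf N+\mathsf F)+h^\infty\big)_{L^2}\quad\text{microlocally in }\mathcal U.
\end{equation}
Write $\|\mathcal Tu_1\|_Z$ for the $L^2$ norm over $Z\cap p^{-1}(J_0)$. Outside $p^{-1}(J_0)$, the function $\mathcal Tu_1$ is $\OO(h^\infty)$.
\begin{lemm}\label{l:far}
Uniformly in $R\geq1$, and up to errors $\OO(h^\infty)$,
\begin{align}
\label{e:far1}\|\mathcal Tu_1\|_{\mathcal C\cap\{Rh^{1/2}\leq\dd\leq\delta\}}&\leq CR^{-N}\mathsf N+CR^{-s}\mathsf F,\\
\label{e:far2}\|\mathcal Tu\|_{L^2(\rr\leq R)}&\leq CR^s(\mathsf N+\mathsf F),\\
\label{e:far3}\|\tilde u\|_{\mathcal H_1}&\leq Ch^{-s/2}(\mathsf N+\mathsf F).
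\end{align}
\end{lemm}
\begin{proof}
We omit the $\OO(h^\infty)$ terms; the iterations below have $\OO(\log(1/h))$ steps, so these terms remain negligible. By~\eqref{e:equation}, microlocally near $K_1$,
$$
u_1=e^{iT\omega/h}U(T)u_1+i\int_0^Te^{it\omega/h}U(t)\chi_0(P)(g+h^{-1}f)\,dt.
$$
Here $|e^{iT\omega/h}|\leq\lambda^s$. Let $Z'\subset p^{-1}(J_0)\cap\{Rh^{1/2}\leq\dd\leq\delta\}$. Let $Z$ contain every $\rho$ within distance $c\,\dd(\rho')$ of $\varphi^{-T}\rho'$ for some $\rho'\in Z'$, with $c$ from Lemma~\ref{l:cones}. We claim that
\begin{equation}\label{e:step}
\|\mathcal Tu_1\|_{Z'}\leq\lambda^s\|\mathcal Tu_1\|_Z+CR^{-N}\mathsf N+Ch^{s/2}\mathsf F.
\end{equation}
Split $\mathcal Tu_1$ into its parts on $Z$ and off $Z$. The first part gives the first term, since $\mathcal TU(T)\mathcal T^*$ is a contraction. For $\rho'\in Z'$ and $\rho\notin Z$, both $R$ and $\rr(\rho)$ are $\OO(\langle\rho-\varphi^{-T}\rho'\rangle_h)$. By~\eqref{e:kernel-U} and Schur's test, the second part contributes $\OO(R^{-N}\|u_1\|_{-N})$. Finally, the integral of the $g$ term is $\OO(\mathsf N)$ in $\YY_N$, and that of the $f$ term is $\OO(h^{s/2}\mathsf F)$ in $L^2$. This proves~\eqref{e:step}.

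Outside a fixed neighborhood of $K_1$, $g$ is microlocally $\OO(h^{N/2}\mathsf N)$. By~\eqref{e:outgoing} and the last statement of Lemma~\ref{l:cones},
\begin{equation}\label{e:edge}
\|\mathcal Tu_1\|_{\mathcal C_\delta}\leq Ch^{N/2}\mathsf N+Ch^{s/2}\mathsf F.
\end{equation}
Let $a(R)$ be the left-hand side of~\eqref{e:far1}. It vanishes for $R>\delta h^{-1/2}$. For smaller $R$, part~(1) of Lemma~\ref{l:cones}, \eqref{e:step}, and~\eqref{e:edge} give
$$
a(R)\leq\lambda^sa(\lambda R)+CR^{-N}\mathsf N+Ch^{s/2}\mathsf F.
$$
Since $0<s<N$, iteration gives~\eqref{e:far1}.

Next let $b(R)=\|\mathcal Tu_1\|_{\{\dd\leq Rh^{1/2}\}}$ for $R\leq\delta h^{-1/2}$. For $R\leq\lambda$ we have $b(R)\leq C\mathsf N$. For larger $R$, use~\eqref{e:step} with
$$
Z'=p^{-1}(J_0)\cap\{h^{1/2}\leq\dd\leq Rh^{1/2}\},\quad
Z=\{\dd\leq Rh^{1/2}/\lambda\}\cup(\mathcal C\cap\{\dd\leq C_1\delta\}),
$$
as allowed by part~(2) of Lemma~\ref{l:cones}. The part of $Z$ in $\mathcal C$ has already been estimated, so
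$b(R)\leq\lambda^sb(R/\lambda)+C(\mathsf N+\mathsf F)$.
Hence $b(R)\leq CR^s(\mathsf N+\mathsf F)$. Together with~\eqref{e:elliptic}, this gives~\eqref{e:far2} when $Rh^{1/2}$ is at most a small constant. Now~\eqref{e:observe} gives~\eqref{e:far3}, which implies~\eqref{e:far2} for the remaining $R$.
\end{proof}

\subsection{Estimate at the trapped set}\label{s:measure}
We show that under~\eqref{e:nu}, the equation $\mathcal P_{t,\beta}\tilde u=h\mathcal Sg_0+\tilde f$ implies
\begin{equation}\label{e:main}
\|u\|_{-N}\leq C(\|g_0\|_N+\mathsf F).
\end{equation}
This proves Proposition~\ref{l:resolvent}. Indeed, we are in the setting of~\S\ref{s:reduction} with $g=g_0-Y_{t,\beta}u$, so that $\mathsf N\leq\|g_0\|_N+C\|u\|_{-N}$. By~\eqref{e:main} and~\eqref{e:far3}, the operator $\mathcal P_{t,\beta}$ is injective. It has index zero, so it is invertible, and the same two estimates give the bounds.

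Suppose that~\eqref{e:main} fails. Along a sequence $h\to0$ we then have $\|u\|_{-N}=1$ and $\|g_0\|_N+\mathsf F\to0$. We may assume that $t,\beta,\nu$ converge, and we denote the limits by the same letters. Note that $\mathsf N$ is bounded and, by~\eqref{e:observe}, $\tilde u$ is polynomially bounded. Passing to a further subsequence, we may assume that
$$
\mu(a):=\lim\langle\Op(a)u,u\rangle
$$
exists for all interior symbols $a$. The functional $\mu$ is positive, and $\langle Yu,u\rangle\to\mu(a)$ for every $Y$ with symbol $a$.

\smallsection{Step 1: $\mu\neq0$}
By~\eqref{e:far2}, $\|\rr^{-N}\mathcal Tu\|_{L^2(\rr\geq R)}\leq CR^{s-N}$. Thus $\|\mathcal Tu\|_{L^2(\rr\leq R)}\geq1/2$ for some fixed $R$. By~\eqref{e:elliptic}, the part of this norm outside $p^{-1}(J_0)$ tends to zero. Take $\theta\geq0$ equal to $1$ on $[1,R]$. Then $\mu$ does not vanish on the symbol from part~5 of Proposition~\ref{l:calculus}.

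\smallsection{Step 2: continuity}
Let $\|a\|_+$ be the supremum over $K_0$ of the norm of $a$ as a sesquilinear form on $\HH^+$. We claim that
\begin{equation}\label{e:continuity}
|\mu(a)|\leq C\|a\|_+.
\end{equation}
By~\eqref{e:elliptic}, we may replace $u$ by $u_1$. Write $\langle\Op(a)u_1,u_1\rangle$ as the integral of $k_{\Op(a)}(\rho',\rho)\mathcal Tu_1(\rho)\overline{\mathcal Tu_1(\rho')}$. The region where $\rr(\rho)>R$ or $\langle\rho-\rho'\rangle_h>R$ contributes at most $C_a/R$.

In the remaining region, with $p(\rho)$ near the support of $\chi_0$, write $\rho=\kappa+h^{1/2}w$ and $\rho'=\kappa+h^{1/2}w'$, where $\kappa=\kappa(\rho)\in K_0$. Decompose $w=z+y$ and $w'=z'+y'$, with $y,y'\in\mathcal V$. By~\eqref{e:shift},
$$
|k_{\Op(a)}(\rho',\rho)|=|\langle(1\otimes a_\kappa)W_w\mathbf g,W_{w'}\mathbf g\rangle|+o(1).
$$
Translation by $y$ maps a bounded subset of $\mathscr S(\mathcal V_+)$ to functions of $\HH^+$ norm $\OO(\langle y_-\rangle^{\ell+1}\langle y_+\rangle^{1-N})$. The pairing in the first factor decays rapidly in $z-z'$. Also, $\langle w-w'\rangle\leq C\langle z-z'\rangle\langle y\rangle\langle y'\rangle$. The main term is therefore at most
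$$
C\|a\|_+\langle w-w'\rangle^{-2n-1}\Lambda(y)\Lambda(y'),\qquad
\Lambda(y):=\langle y\rangle^{2n+1}\langle y_-\rangle^{\ell+1}\langle y_+\rangle^{1-N},
$$
with $C$ independent of $R$. By~\eqref{e:dpm} and~\eqref{e:integers}, at both points $\Lambda\leq C\rr^{N-1}$ in $\mathcal C$, and $\Lambda\leq C\rr^{-s-1}$ outside $\mathcal C$. Sum~\eqref{e:far1} and~\eqref{e:far2} over dyadic regions. Since $\mathsf F\to0$, the upper limit of $\|\Lambda\mathcal Tu_1\|_{\{\rr\leq2R\}}$ is bounded independently of $R$. Schur's test gives $|\mu(a)|\leq C\|a\|_++C_a/R$, and~\eqref{e:continuity} follows.

Thus $\mu(a)$ depends only on $a|_{K_0}$, and $\mu$ extends to the completion of the space of symbols in $\|\cdot\|_+$. This completion contains every uniformly bounded, weakly continuous family $B$ of forms on $\HH$. To see this, put $S_R=\chi(|y|/R)\chi(|D_y|/R)$. Then $\|S_R-1\|_{\HH^+\to\HH}\to0$, so the symbols $S_R^*BS_R$ converge to $B$. This approximation also shows that $\mu(B)\geq0$ when $B\geq0$.

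Let $Q(\phi)=\|\phi\|_{\HH}^2$. By positivity, $|\mu(B)|\leq\mu(Q)\sup\|B\|$ for Hermitian forms $B$ on $\HH$. By Step~1, $\mu(Q)>0$.

\smallsection{Step 3: the transport equation}
Let $a$ be differentiable, and take $Y$ from part~4 of Proposition~\ref{l:calculus} for $\chi_1a$. Microlocally in $\mathcal U$, the function $v=(P+hY_{t,\beta}-\omega)u$ equals $hg_0+f$. Therefore
$$
\frac{\langle Yv,u\rangle-\langle Yu,v\rangle}{ih}
=\big\langle\big(\dot Y+i(Y_{t,\beta}^*Y-YY_{t,\beta})-2\nu Y\big)u,u\big\rangle
$$
tends to zero. With $v_0=it[\dot\varpi,\varpi]$, this says that
\begin{equation}\label{e:transport}
\mu\big(\dot a+\beta(\varpi^*a+a\varpi)+i(v_0^*a-av_0)-2\nu a\big)=0.
\end{equation}
This identity also holds for $a=Q'_\pm$ and $a=Q''$, where
$$
Q'_\pm:=\varpi^*B'_\pm\varpi,\qquad Q'':=(1-\varpi)^*B''(1-\varpi).
$$
Indeed, approximating $B_0$ in~\eqref{e:average} by symbols gives differentiable symbols which converge to these forms in $\|\cdot\|_+$, together with their derivatives.

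The terms containing $\dot\varpi$ or $v_0$ contribute $\OO(\delta_1)\mu(Q)$, with a constant depending only on the objects of~\S\ref{s:model}. The term containing $\beta$ vanishes for $Q''$ and equals $2\beta Q'_\pm$ for $Q'_\pm$. By~\eqref{e:lyapunov},
\begin{align*}
(\gamma+2c_0+\nu)\,\mu(Q'')&\leq C\delta_1\mu(Q),\\
(2c_0+\nu-\beta)\,\mu(Q'_+)&\leq C\delta_1\mu(Q),\\
(\beta-\nu-\gamma+2c_0)\,\mu(Q'_-)&\leq C\delta_1\mu(Q).
\end{align*}
By~\eqref{e:nu}, the first coefficient and at least one of the other two are at least $c_0$. For small $\delta_1$ we have $Q\leq C(Q'_\pm+Q'')$, so $\mu(Q)\leq C\delta_1\mu(Q)$. Here $C$ does not depend on $\delta_1$, $s$, or $L$. Fixing $\delta_1<1/C$ gives a contradiction, which proves~\eqref{e:main}.

\section{Trace formula}\label{s:trace}

Let $A$ be the operator of~\S\ref{s:A}. Put $\mathcal E=\mathbf 1_I(P)$ and $q(x)=3x^2-2x^3$.
\begin{prop}\label{l:trace}
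We have $\|[\mathcal E,A]\|_{\HS}^2+\|\mathcal E(A^2-A)\|_{\HS}^2=\OO(\eta)$ and
\begin{equation}\label{e:trace}
\Tr\big(\mathcal Eq(A)\big)=(2\pi h)^{-m}\int_{K\cap p^{-1}(I)}\mathbf n_\gamma\,d\kappa+\OO(\eta).
\end{equation}
\end{prop}
We start with the commutator. Let $E\in\partial I$. The operator $P$ is compact and self-adjoint, so $D_E$ has an eigenbasis. For eigenvalues $\lambda,\lambda'$ with $\lambda\lambda'\leq0$, the matrix entries satisfy
$|A_{\lambda\lambda'}|\leq(|A_{\lambda\lambda'}|+|\dot A_{\lambda\lambda'}|)/(1+|\lambda|)$.
Hence Lemma~\ref{l:HS}, applied to $A$ and $\dot A$, bounds $[\mathcal E,A]$.

Let $\phi_{\kappa j}$, $1\leq j\leq\mathbf n_\gamma$, be an orthonormal basis of the range of $\mathbf g_\kappa\mathbf g_\kappa^*\otimes\varpi_1$, and put $e_{\kappa j}=e_\kappa\phi_{\kappa j}$. For any bounded $B$,
\begin{equation}\label{e:trace-Op}
\Tr\big(B\Op(\chi_1\varpi_1)\big)=(2\pi h)^{-m}\int_{K_1}\chi_1\sum_j\langle Be_{\kappa j},e_{\kappa j}\rangle\,d\kappa.
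\end{equation}
Since $(P-p(\kappa))^2e_{\kappa j}=\OO(h)$, the spectral theorem gives
\begin{equation}\label{e:chebyshev}
\big\|\big(\mathcal E-\mathbf 1_I(p(\kappa))\big)e_{\kappa j}\big\|\leq C\big\langle h^{-1/2}\dist(p(\kappa),\partial I)\big\rangle^{-2}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{l:trace} in case~(A)]
We have $\mathcal E=\mathcal E\chi_0(P)$, and $\chi_0(P)(A^2-A)$ has symbol $0$. This gives the second Hilbert--Schmidt bound. Write $q(A)=(3A-2A^2)A$. By part~2 of Proposition~\ref{l:calculus}, replacing the last factor by $\Op(\chi_1\varpi_1)$ changes the trace by $o(h^{-m})$. For $\kappa\in K_0$ we have $(3A-2A^2)e_{\kappa j}=e_{\kappa j}+o(1)$. Now~\eqref{e:trace} follows from~\eqref{e:trace-Op}, \eqref{e:chebyshev}, and dominated convergence.
\end{proof}
For case~(B) we need two lemmas. The first is where the third derivatives of $K$ are used.
\begin{lemm}\label{l:parity}
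In case~(B), uniformly for $\kappa\in K_0$,
$$
\|(A-1)e_{\kappa j}\|=\OO(h^{1/2}),\qquad\sum_j\langle(A-1)e_{\kappa j},e_{\kappa j}\rangle=\OO(h).
$$
\end{lemm}
\begin{proof}
Parametrize $K$ near $\kappa$ by a $C^3$ map $\iota$ defined near $0\in T_\kappa K$, with $\iota(0)=\kappa$ and $d\iota(0)$ the identity. Let $\jmath\in C^2$ be the density of the symplectic volume, multiplied by a cutoff equal to $1$ near $0$. With $\epsilon=h^{1/2}$ and $\mathbf b$ as in Lemma~\ref{l:A}, formula~\eqref{e:Theta} gives $Ae_\kappa\phi=e_\kappa A_\epsilon\phi+\OO(h^\infty)$, where
$$
A_\epsilon=(2\pi)^{-m}\int_{T_\kappa K}\Theta(\epsilon,w)\,\mathbf b_{\iota(\epsilon z)}\,\Theta(\epsilon,w)^*\jmath(\epsilon z)\,dz,\qquad
w=\int_0^1d\iota(t\epsilon z)z\,dt.
$$
This expression makes sense for small $\epsilon$ of either sign. Applied to $\phi\in\mathscr S$, the integrand is $C^2$ in $\epsilon$ with values in $L^2$. By~\eqref{e:Theta}, differentiating in $\epsilon$ only changes the profiles within bounded subsets of $\mathscr S$ and adds factors polynomially bounded in $z$. Each term still contains the inner product of packets at $\kappa$ and $\iota(\epsilon z)$, with semiclassical parameter $\epsilon^2$. By part~1 of Proposition~\ref{l:packets}, the integrand and its first two derivatives are thus $\OO(\langle z\rangle^{-\infty})$. Hence
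$$
A_\epsilon\phi=A_0\phi+\epsilon A'\phi+\OO(\epsilon^2)_{L^2},\qquad A_0=1\otimes\varpi_1.
$$
Since $A_0\phi_{\kappa j}=\phi_{\kappa j}$, this gives the first estimate.

The operators $\mathbf b$ have even Weyl symbols, so they commute with $\mathcal I$. By~\eqref{e:parity} and the substitution $z\mapsto-z$, we get $A_{-\epsilon}=\mathcal IA_\epsilon\mathcal I$, and so $\mathcal IA'\mathcal I=-A'$. The span of the $\phi_{\kappa j}$ is invariant under $\mathcal I$. Therefore $\sum_j\langle A'\phi_{\kappa j},\phi_{\kappa j}\rangle=0$, which gives the second estimate.
\end{proof}
\begin{lemm}\label{l:energy}
In case~(B), $(2\pi h)^m\Tr(\mathcal EA)=\int_{K\cap p^{-1}(I)}\mathbf n_\gamma\,d\kappa+\OO(h)$.
\end{lemm}
\begin{proof}
By~\eqref{e:trace-Op} and~\eqref{e:chebyshev}, we only need to consider $\kappa$ with $p(\kappa)$ close to an endpoint $E$ of $I$. Take $E=E_1$; the other endpoint is treated in the same way. Put $e=e_{\kappa j}$ and $x=h^{-1/2}(E-p(\kappa))$.

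The operator $(dp(\kappa))^w$ acts only on the factor $\mathbf g_\kappa$ of $\phi_{\kappa j}$. Its spectral density $m_0$ in this state is a centered Gaussian, whose variance $\varsigma(\kappa)^2>0$ is $C^1$ in $\kappa$. With $\Phi$ the standard normal distribution function, we claim that
\begin{equation}\label{e:gauss}
\langle\mathbf 1_{(-\infty,E]}(P)e,e\rangle=\Phi(x/\varsigma(\kappa))+\OO(h^{1/2}\langle x\rangle^{-2}).
\end{equation}
Let $\theta=\mathbf 1_{(-\infty,0]}*\zeta$, where $\int\zeta=1$ and $\hat\zeta\in C_0^\infty$ has small support. Then $\theta-\mathbf 1_{(-\infty,0]}$ decays rapidly. By~\eqref{e:psi} and~\eqref{e:local}, $\|\langle D_E\rangle^{-1}e\|^2\leq Ch^{1/2}\langle x\rangle^{-2}$. We may therefore replace the left-hand side of~\eqref{e:gauss} by $\langle\theta(D_E)e,e\rangle$, which involves $U(t)$ only for small $t$.

Since $dp\neq0$, there are Fourier integral operators $B,B'$, microlocally inverse to each other near $\kappa$, which conjugate $P-E$ to $-ih\partial_{x_1}$ on $\mathbb R^n$; see~\cite[Theorem~12.3]{Zw}. Finitely many such pairs suffice. By part~3 of Proposition~\ref{l:packets}, $Be$ and $B'^*e$ are packets at a point with $\xi_1=p(\kappa)-E$. Their leading profiles are multiples of $\mathcal M\phi_{\kappa j}$, and their inner product is $1+\OO(h^\infty)$. Taking Fourier transforms, we find
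$$
\langle\theta(D_E)e,e\rangle=\int_{\mathbb R}\theta\big(h^{-1/2}(\lambda-x)\big)\big(m_0(\lambda)+h^{1/2}m_1(\lambda)\big)\,d\lambda+\OO(h^\infty),
$$
where $m_1$ is bounded in $\mathscr S$ and $\int m_1=\OO(h^\infty)$. This implies~\eqref{e:gauss}.

The error in~\eqref{e:gauss} has integral $\OO(h)$ over $K_1$. It remains to integrate $\Phi(x/\varsigma)-\mathbf 1_{x\geq0}$. Use a partition of unity and coordinates on $K$ which include $p$. Freezing $\varsigma$ and the density at $p=E$ changes the integral by $\OO(h)$. The resulting integrand is odd in $x$, so its integral vanishes.
\end{proof}
\begin{proof}[Proof of Proposition~\ref{l:trace} in case~(B)]
Write
$$
q(A)=A-(A-1)A-2(A-1)A(A-1)
$$
and use~\eqref{e:trace-Op}. For $\kappa\notin K_0$, both $\mathcal Ee_{\kappa j}$ and $\mathcal EAe_{\kappa j}$ are $\OO(h^\infty)$, since $\mathcal E=\mathcal E\chi_0(P)$. The first term is handled by Lemma~\ref{l:energy}.

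The second term leads to the integral of $\sum_j\langle(A-1)e_{\kappa j},\mathcal Ee_{\kappa j}\rangle$. By Lemma~\ref{l:parity} and~\eqref{e:chebyshev}, replacing $\mathcal E$ by $\mathbf 1_I(p(\kappa))$ changes this integral by $\OO(h)$. After the replacement, the integrand is $\OO(h)$.

The third term leads to the integral of $\sum_j\|\mathcal E(A-1)e_{\kappa j}\|^2=\OO(h)$. This proves~\eqref{e:trace}. Since $A\geq0$, we have $A^2\leq\|A\|A$, so the third term also bounds $\|\mathcal E(A^2-A)\|_{\HS}^2$.
\end{proof}

\section{Weyl law for resonances}\label{s:weyl}

We now prove Theorem~\ref{t:weyl}. The operators $\Pi,V,A$ have been fixed. We next take a large constant $L\geq\gamma$, and then let $h\to0$. The constants in $\OO(L^{-1})$ and $\OO(L^{-2})$ below are independent of $L$; the terms $o(1)$ and $\OO(\eta)$ may depend on it.

\subsection{Reduction to a winding number}
Apply Proposition~\ref{l:resolvent} with $s=k_0$. The operator $\mathcal P_{1,-L}(\omega)$ is invertible in the whole strip $-\gamma-c\leq h^{-1}\Im\omega\leq c$. Put $\mathcal K=\mathcal K_{1,-L}$ and consider, on $\YY_N$,
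$$
G_{t,\beta}(\omega):=1+(Y_{t,\beta}-Y_{1,-L})\mathcal K(\omega).
$$
By cyclicity, $\det G_{0,0}=\det(\mathcal P\mathcal P_{1,-L}^{-1})$. By Gohberg--Sigal theory~\cite{GoSi}, the zeros of $F:=\det_2G_{0,0}$ are therefore the resonances, with the correct multiplicities. Whenever~\eqref{e:nu} holds, the resolvent identity gives
\begin{equation}\label{e:G-inverse}
G_{t,\beta}^{-1}=1-(Y_{t,\beta}-Y_{1,-L})\mathcal K_{t,\beta}=\OO(1)_{\YY_N\to\YY_N}.
\end{equation}
By part~2 of Proposition~\ref{l:framework}, for each $Y\in\LL$ and real $E$ we have
\begin{equation}\label{e:K}
Y\big(D_E+Y_{1,-L}-h^{-1}(\omega-E)\big)\mathcal K(\omega)=Y+\OO(h^\infty).
\end{equation}
Let $E\in\partial I$ and $\omega=E+\OO(h)$. The identity~\eqref{e:K} also holds with $Y\psi_1(D_E)$ in place of $Y$, since this operator is microlocalized on $K_1\times K_1$. By~\eqref{e:psi},
$$
Y\mathcal K=Y\psi_0(D_E)\mathcal K+Y\psi_1(D_E)\big(1-Y_{1,-L}\mathcal K+h^{-1}(\omega-E)\mathcal K\big)+\OO(h^\infty).
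$$
Lemma~\ref{l:HS} now shows that on $\YY_N$,
\begin{equation}\label{e:G-HS}
\|G_{t,\beta}(\omega)-1\|_{\HS}^2=\OO(\eta)\qquad\text{when }\dist(\omega,\partial I)=\OO(h).
\end{equation}

By~\eqref{e:det}, \eqref{e:G-inverse}, and~\eqref{e:G-HS}, we have $|F(\omega)|\leq e^{C\eta}$ for such $\omega$, and $|F(E)|\geq e^{-C\eta}$ for $E\in\partial I$. Apply the argument principle to the rectangle $I+i[-\gamma h,0]$. If its vertical sides contain zeros, first move them outward by an arbitrarily small amount. By Lemma~\ref{l:jensen} for $z\mapsto F(E+hz)$, the vertical sides contribute $\OO(\eta)$.

On the horizontal sides we use Lemma~\ref{l:homotopy}. On the upper side, the family $G_{t,-tL}$, $t\in[0,1]$, satisfies~\eqref{e:nu} and joins $G_{0,0}$ to $1$. On the lower side, the family $G_{t,tL}$ satisfies~\eqref{e:nu}. Denoting the left-hand side of~\eqref{e:weyl} by $\mathcal N$, we obtain
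\begin{equation}\label{e:count}
\mathcal N=\wind G+\OO(\eta),\qquad G(E):=1+2iL\,\Pi\,\mathcal K(E-i\gamma h).
\end{equation}

\subsection{Deformation to an explicit family}
Write $(D_E\mp iL)^{-1}$ as a Laplace transform of $U(\pm t)$. By~\eqref{e:group}, its norm on $\YY_N$ is $\OO(L^{-1})$ for large $L$. If the symbol of $Z\in\LL$ vanishes on $K_0$, then uniformly for $E\in I$,
\begin{equation}\label{e:small}
(D_E\mp iL)^{-1}Z=o(1)_{\YY_{-N}\to\YY_N}.
\end{equation}
Indeed, $\chi_0(P)Z$ has symbol $0$, while $1-\chi_0(P)$ is $hD_E$ times a smooth function of $P$.

Use~\eqref{e:K} with $Y=\Pi$ and $\omega=E-i\gamma h$:
$$
\begin{gathered}
(D_E-iL)\Pi\mathcal K=\Pi-(V+i\gamma)\Pi\mathcal K+Z\mathcal K+\OO(h^\infty),\\
Z=[D_E+V,\Pi]+iL(\Pi^2-\Pi).
\end{gathered}
$$
By~\eqref{e:kato} and~\eqref{e:small}, this first gives $\Pi\mathcal K=\OO(L^{-1})+o(1)$ on $\YY_N$, and then $\Pi\mathcal K=(D_E-iL)^{-1}\Pi+\OO(L^{-2})+o(1)$. Define
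$$
u_E:=\frac{D_E+iL}{D_E-iL},\qquad G^Y(E):=1+(u_E-1)Y\quad\text{for }Y\in\LL.
$$
We have shown that $G=G^\Pi+\OO(L^{-1})+o(1)$ on $\YY_N$. By~\eqref{e:psi} and Lemma~\ref{l:HS}, $\|G^Y-1\|_{\HS}^2=\OO(\eta)$ on $\partial I$, both on $\YY_N$ and on $L^2$. If $\dot Y\in\LL$, then $[u_E^{\pm1},Y]=\OO(L^{-1})$, and on either space
\begin{equation}\label{e:almost}
G^Y(E)\big(1+(u_E^{-1}-1)Y\big)=1+(u_E-1)(u_E^{-1}-1)(Y^2-Y)+\OO(L^{-1}).
\end{equation}

For $Y=\Pi$, the middle term is $o(1)$ on $\YY_N$ by~\eqref{e:small}. Since $G^\Pi$ has index zero, it is invertible, with a bound independent of large $L$. Lemma~\ref{l:homotopy} on $\YY_N$ thus applies to $G$ and $G^\Pi$.

For $Y=\Pi_t$, the middle term has $L^2$ norm at most $\frac4{10}+o(1)$ by~\eqref{e:Pi-t}. Lemma~\ref{l:homotopy} on $L^2$ thus applies to $G^\Pi$ and $G^A$. Altogether,
\begin{equation}\label{e:count2}
\mathcal N=\wind G^A+\OO(\eta).
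\end{equation}

\subsection{Computation of the winding number}
All norms are now taken on $L^2$. We have $u_E=e^{2\pi i\vartheta_E}$, where $\vartheta_E=\pi^{-1}\arccot(D_E/L)$ and $\arccot$ takes values in $(0,\pi)$. Put
$$
f_E:=\vartheta_E-\vartheta_{E_0},\qquad X_E:=Af_EA.
$$
The derivative of $\arccot$ has an integrable Fourier transform, so $\|[\vartheta_E,A]\|\leq C\|\dot A\|/L$. Since $f_E(1-\chi_0(P))=\OO(Lh)$, we also have $f_E(A^2-A)=o(1)$. It follows that $\|X_E^k-f_E^kA\|\leq C^k(L^{-1}+o(1))$ for $k\geq1$. Summing the exponential series gives
$$
e^{2\pi iX_E}=1+(e^{2\pi if_E}-1)A+\OO(L^{-1})+o(1).
$$
Multiplying by $G^A(E_0)$ and using the same bounds, we get
\begin{equation}\label{e:exp}
G^A(E)=e^{2\pi iX_E}G^A(E_0)+\OO(L^{-1})+o(1).
\end{equation}

Let $X=X_{E_1}$ and $X'=\mathcal EA\mathcal E$. As functions of $P$, we have $|f_{E_1}-\mathcal E|\leq C_L\sum_j\langle D_{E_j}\rangle^{-1}$. Also,
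$$
A\mathcal EA-X'=[A,\mathcal E]A+\mathcal E(A^2-A)+\mathcal EA(1-\mathcal E).
$$
By Lemma~\ref{l:HS} and Proposition~\ref{l:trace}, the operators $X-X'$ and $X'^2-X'=\mathcal E(A\mathcal EA-X')\mathcal E$ have Hilbert--Schmidt norm $\OO(\eta^{1/2})$. Hence $X(t)=(1-t)X'+tX$ satisfies
\begin{equation}\label{e:X}
\|X-X'\|_{\HS}+\|X(t)^2-X(t)\|_{\HS}=\OO(\eta^{1/2}),\qquad0\leq t\leq1.
\end{equation}
In particular $\|e^{2\pi iX}-1\|_{\HS}^2=\OO(\eta)$, and Lemma~\ref{l:homotopy} applies to the two families in~\eqref{e:exp}. Now $X_{E_0}=0$ and
$$
{\det}_2\,e^{2\pi iX_E}=\exp\Tr\big(2\pi iX_E+1-e^{2\pi iX_E}\big).
$$
Using the product formula in~\eqref{e:det}, we find
$$
\wind G^A=\Tr\Big(X-\frac{\sin2\pi X}{2\pi}\Big)+\OO(\eta)=\Tr q(X)+\OO(\eta).
$$
The second equality follows from~\eqref{e:X}, because $x-(2\pi)^{-1}\sin2\pi x-q(x)$ is $\OO((x^2-x)^2)$ on bounded sets.

Next, $\partial_t\Tr q(X(t))=6\Tr\big((X(t)-X(t)^2)(X-X')\big)=\OO(\eta)$, so we may replace $X$ by $X'$. Finally, write $A$ as a block matrix with respect to $\mathcal E$ and $1-\mathcal E$. Each term of $\mathcal Eq(A)\mathcal E-q(X')$ contains two off-diagonal blocks, so its trace is $\OO(\|[\mathcal E,A]\|_{\HS}^2)=\OO(\eta)$. By~\eqref{e:count2} and~\eqref{e:trace},
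$$
\mathcal N=\Tr\big(\mathcal Eq(A)\big)+\OO(\eta)=(2\pi h)^{-m}\int_{K\cap p^{-1}(I)}\mathbf n_\gamma\,d\Vol_\sigma+\OO(\eta).
$$
This proves Theorem~\ref{t:weyl}.

\appendix
\section{Example: trapping on a totally geodesic hypersurface}\label{s:example}

Let $(\Sigma,\tilde g)$ be a closed manifold of dimension $n-1\geq2$. On $\mathbb R_r\times\Sigma$, take a metric $g=dr^2+g_r$ with $g_r=\cosh^2r\,\tilde g$ for large $|r|$. It is even and asymptotically hyperbolic, so the assumptions of~\S\ref{s:assumptions} hold with $p=|\xi|_g$; see~\cite[\S4.4 and Appendix~A]{Dy15}. Assume that for some $0<a\leq b$,
$$
r\,\partial_rg_r>0\quad\text{for }r\neq0,\qquad
a^2g_0\leq\tfrac12\partial_r^2g_r|_{r=0}\leq b^2g_0.
$$
Along a geodesic $(r(t),\theta(t))$ we have $\ddot r=\frac12\partial_rg_r(\dot\theta,\dot\theta)$. Thus $r^2$ is convex, and $K=\{r=\xi_r=0\}$ is smooth and symplectic.

The linearized flow on $\mathcal V$ is $\ddot y=\mathsf k(t)y$, with $a^2\leq\mathsf k\leq b^2$. The Riccati equation $\dot v+v^2=\mathsf k$ has exactly one global solution with values in $[a,b]$ and one with values in $[-b,-a]$. These solutions define $\mathcal V_\pm$ and show that $a\leq\nu_{\min}\leq\nu_{\max}\leq b$.

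If $b/a<(2k+3)/(2k+1)$, Theorem~\ref{t:weyl} shows that each of the bands $0,\dots,k$ contains
$$
(2\pi h)^{1-n}\big(c_{n-1}\Vol(\Sigma,g_0)(E_1^{n-1}-E_0^{n-1})+\OO(h)\big)
$$
resonances with real part in $[E_0,E_1]$. Here $c_{n-1}$ is the volume of the unit ball in $\mathbb R^{n-1}$. The metric $g_0$ is arbitrary. If its curvature is less than $-b^2$, the flow along $K$ expands faster than the normal flow, and $r$-normal hyperbolicity fails already for $r=1$.

To see that the remainder is optimal, let $g_r=\cosh^2r\,\tilde g$ for all $r$, with $(\Sigma,\tilde g)$ the round sphere. Separation of variables leads to the P\"oschl--Teller potential. The resonances with $\Re\omega\in[E_0,E_1]$ are
$$
\omega=h\Big(\sqrt{l(l+n-2)-(n-2)^2/4}-i\big(k+\tfrac12\big)\Big),\qquad k,l\in\mathbb N_0,
$$
with multiplicities comparable to $l^{n-2}$. As $h$ varies, the counting function in~\eqref{e:weyl} with $\gamma=1$ therefore has jumps comparable to $h^{2-n}=h^{1-m}$. Hence $\OO(h)$ cannot be replaced by $o(h)$.

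\end{document}
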